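\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\title[Degenerations with K\"ahler central fibre]{Lower semicontinuity of
plurigenera in degenerations with K\"ahler central fibre}
\author{Claude}
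\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\X\to\Delta$ be a proper family over a disc whose reduced central fibre
is a K\"ahler space, with arbitrary singularities. We show that all nearby
fibres belong to Fujiki's class $\mathcal C$, and that they are K\"ahler if the
degeneration has simple normal crossings. We then show that the $m$-genera of
the components of the central fibre add up to at most the $m$-genus of a
nearby fibre. This proves Nakayama's lower semicontinuity conjecture for
K\"ahler central fibres, with no positivity assumption on the total space or on
the other fibres. The first result comes from a spectral gap estimate. For the
second we run a minimal model program on the reducible central fibre, scaled
by classes that need not extend to $(1,1)$-classes on the total space.
\end{abstract}
\maketitle

\section{Introduction}
Nakayama conjectured that plurigenera are lower semicontinuous in every
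degeneration whose central fibre has all its components in Fujiki's class
$\mathcal C$ \cite[Conjecture~L]{Nak87}. We prove this when the central fibre
is a K\"ahler space. Let $p\colon\X\to\Delta$ be a proper surjective holomorphic
map to a disc, with fibres $X_t$. We call a complex space \emph{K\"ahler} if
its reduction is covered by open sets carrying smooth strictly
plurisubharmonic functions whose differences are locally real parts of
holomorphic functions. The plurigenera $P_m$ of an irreducible compact space
are those of a resolution.

\begin{theorem}\label{main}
Suppose that $\X$ is normal, the fibres of $p$ are connected, and $X_0$ is
K\"ahler. Let $\Gamma_1,\dots,\Gamma_r$ be the irreducible components of
$X_0$. Then, after shrinking $\Delta$,
$$
 \sum_{i=1}^r P_m(\Gamma_i)\le P_m(X_t)
 \qquad\text{for all $m\ge1$ and all $t\ne0$.}
$$
\end{theorem}

The central fibre may be nonreduced and arbitrarily singular. If its
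singularities are canonical, equality holds.

\begin{corollary}\label{canonical}
Let $p\colon\X\to\Delta$ be proper and flat, and let $X_0$ be a K\"ahler variety
with canonical singularities. Then, after shrinking $\Delta$,
$P_m(X_t)=P_m(X_0)$ for all $m\ge1$ and all $t$.
\end{corollary}

Theorem~\ref{main} also shows that the nearby fibres are of general type as
soon as one $\Gamma_i$ is, as predicted by Koll\'ar \cite[Conjecture~4]{Kol22}.

For projective morphisms, Nakayama deduced the inequality from the minimal
model conjectures \cite{Nak86}. Takayama proved it unconditionally \cite{Tak},
building on Siu's theorem for smooth projective families \cite{Siu}.
Invariance of plurigenera in smooth families is due to
Li--P\u{a}un--Wang--Zhou when the total space is K\"ahler \cite{LPWZ}, and to
Hu--Liu when only the fibres are \cite[Corollary~1.2]{HLa}. Extension of
pluricanonical forms in K\"ahler and Fujiki degenerations is studied in
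\cite{CRW} and its sequel \cite{MII}, where the program is run on a K\"ahler
total space. Koll\'ar proved Corollary~\ref{canonical} for $X_0$ projective of
general type \cite[Theorem~1]{Kol21}.

In Theorem~\ref{main} the total space need not be bimeromorphic to a K\"ahler
manifold. For instance, take a disc of K3 surfaces whose periods span
$H^2(X_0,\C)$. Then no nonzero flat class remains of type $(1,1)$.

We do not settle Nakayama's conjecture in full. The case in which the
$\Gamma_i$ lie in $\mathcal C$ but their union is not K\"ahler remains open here.

\smallskip
\noindent\textbf{K\"ahler stability.}\enspace
Kodaira and Spencer showed that small deformations of a compact K\"ahler
manifold are K\"ahler \cite{KS}. This fails for singular spaces \cite{Moi}.
Bingener recovered it when $H^2(X_0,\R)\to H^2(X_0,\cO)$ is surjective
\cite{Bin}, a condition that already fails for type III degenerations of K3
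surfaces. We show that up to bimeromorphic equivalence no condition is needed.

\begin{theorem}[Deformations of K\"ahler spaces]\label{stability}
Let $p\colon\X\to\Delta$ be proper and surjective, with $X_0$ K\"ahler. Then
the following hold for all sufficiently small $t$.
\begin{enumerate}
\item If $\X$ is smooth and $X_0$ is a divisor with simple normal crossings
support, then $X_t$ is K\"ahler.
\item In general, every irreducible component of $X_t$ is in class $\mathcal C$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{stability} uses only classical tools.
Theorem~\ref{main} also depends on recent preprints: the transcendental
base-point-free theorem of Hacon--Xie \cite{HX}, Ou's criterion for
uniruledness \cite{Ou}, and termination with scaling by Hu--Liu \cite{HLb},
which rests on OpenAI's K\"ahler abundance theorem \cite{OAI}. For klt pairs,
termination is also due to Hacon--Wang \cite{HW}.

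\smallskip
\noindent\textbf{Sketch of proof.}\enspace
After resolving, we measure everything in a metric that is cylindrical along
$X_0$. The K\"ahler potentials of $X_0$ give a closed real $2$-form whose
$(0,2)$-part on $X_t$ has size $|t|^\kappa$, for a fixed $\kappa>0$. Adding a
conical potential makes its $(1,1)$-part at least of size $|t|^{2\varepsilon}$,
with $\varepsilon$ as small as we like. The first positive eigenvalue of the
Laplacian on $X_t$ decays no faster than a power of $1/|\log|t||$. The error is
therefore small compared with both the positivity and the spectral gap, and
Hodge theory removes it (Section~\ref{nearby}).

For Theorem~\ref{main} we contract on the central fibre and extend each
contraction over the disc. This method was used for normal fibres in
\cite{Kol21,HLR,HX,HLa}. Our fibre is reducible, so we contract its strata
separately and glue the targets. Whole components may disappear, but these
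carry no pluricanonical forms. Special termination gives a model on which the
canonical class is nef along the central fibre (Section~\ref{mmp}).
By Theorem~\ref{stability}, abundance applies to the nearby fibres. It
produces a klt pluricanonical divisor on the total space, and we conclude by
torsion freeness, as in Nakayama's approach (Section~\ref{extension}).

\section{The nearby fibres}\label{nearby}
All spaces over $\Delta$ are considered near their compact central fibres, and
we shrink $\Delta$ freely. Resolutions are taken projective. A space that is
projective over a compact K\"ahler space is K\"ahler \cite[II.1.3.1]{Var}.
So the central fibre stays K\"ahler under finite maps and projective
modifications.

Call $p\colon\W\to\Delta$ \emph{prepared} if $\W$ is a manifold of dimension
$n+1$, the map $p$ is proper, and smooth over $\Delta\setminus\{0\}$, and
$D=(W_0)_{\rm red}=\sum D_a$ is a K\"ahler simple normal crossings (snc)
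divisor. In this section $p$ is prepared. Cover $D$ by finitely many
relatively compact charts $(x,z)$ in which $t=\prod x_a^{m_a}$ and $|x_a|<1$.
Put $\kappa=1/\max m_a$ and $u=-\log|t|$. Fix smooth Hermitian metrics $g_0$
on $T_\W$ and $g$ on $T_\W(-\log D)$.

We write tensors on $\W\setminus D$ in the frame $dx_a/x_a$, $dz_j$ and its
conjugate. We say that a tensor is $O(h)$ if its coefficients, and all their
iterated derivatives along the dual frame, are bounded by constant multiples
of $h$. This property is preserved by $d$ and $d^c$. A smooth function on $\W$
vanishing on $D$ is bounded by a multiple of $\prod|x_a|\le|t|^\kappa$, and its
derivatives along the frame again vanish on $D$. So it is $O(|t|^\kappa)$.

\begin{lemma}\label{form}
There is a closed real $2$-form $\Omega$ near $D$ with the following property.
For every $0<\varepsilon<\kappa/2$ there are a smooth function $\psi$ on
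$\W\setminus D$ and $c>0$ such that, for small $t\neq0$, the form
$\Omega_\varepsilon=\Omega+dd^c\psi$ and its $(1,1)$-part $\omega$ satisfy
$$
 \omega=O(1),\qquad \Omega_\varepsilon-\omega=O(|t|^\kappa),\qquad
 \omega\ge c\,(g_0+|t|^{2\varepsilon}g).
$$
\end{lemma}
\begin{proof}
Normalize $d^c$ so that $d^c\operatorname{Re}f=d\operatorname{Im}f$ for
holomorphic $f$. On a sufficiently fine finite cover $\{U_i\}$ of $D$ by open
subsets of $\W$, the K\"ahler potentials extend to strictly plurisubharmonic
functions $\varphi_i$, and there are holomorphic $f_{ij}=-f_{ji}$ such that
$$
 e_{ij}=\varphi_i-\varphi_j-\operatorname{Re}f_{ij}
$$
vanishes on $D$. The function $f_{ij}+f_{jk}+f_{ki}$ has zero real part on $D$,
so it is locally constant there. After shrinking, its imaginary part is the
sum of a locally constant cocycle and a cocycle $r_{ijk}$ of functions
vanishing on $D$. A partition of unity gives $r_{ijk}=s_{ij}+s_{jk}+s_{ki}$
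with $s_{ij}=-s_{ji}$ vanishing on $D$. Then
$$
 b_{ij}=d^c\varphi_i-d^c\varphi_j-d(\operatorname{Im}f_{ij}-s_{ij})
       =d^ce_{ij}+ds_{ij}
$$
is a cocycle of $1$-forms which is $O(|t|^\kappa)$. Write $b_{ij}=b_i-b_j$ with
$b_i=O(|t|^\kappa)$. The forms $dd^c\varphi_i-db_i$ glue to a closed form
$\Omega$.

Let $\ell_a=\log\|\sigma_a\|^2$, where $\sigma_a$ is the section defining $D_a$
and the norm is smooth. Put $\psi=\delta\sum_a e^{\varepsilon\ell_a}$, which is
$O(1)$. We have
$$
 dd^ce^{\varepsilon\ell_a}
 =e^{\varepsilon\ell_a}(\varepsilon^2d\ell_a\wedge d^c\ell_a
   +\varepsilon\,dd^c\ell_a).
$$
Both $dd^c\ell_a$ and $\partial\ell_a-dx_a/x_a$ extend smoothly across $D$, and
$|x_a|\ge|t|$. So for small $\delta>0$ we get
$dd^c(\varphi_i+\psi)\ge2c\,(g_0+|t|^{2\varepsilon}g)$ with $c>0$. Since
$2\varepsilon<\kappa$, the term $db_i$ is absorbed for small $t$.
\end{proof}

For a closed Riemannian manifold $M$, let $\lambda(M)$ be the least positive
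eigenvalue of the Hodge Laplacian on forms of all degrees. Then $1/\lambda(M)$
is the best constant $C$ such that every exact form $v$ has a primitive $w$
with $\|w\|^2\le C\|v\|^2$. Hence an $A$-bi-Lipschitz change of metric alters
$\lambda(M)$ at most by a power of $A$ depending on $\dim M$ \cite{Dod}.

\begin{lemma}\label{gap}
There is $C>0$ such that $\lambda(W_t,g)\ge u^{-C}$ for all small $t\ne0$.
\end{lemma}
\begin{proof}
We stretch all necks at a uniform rate. In a chart put $u_a=-\log|x_a|$, so that
$u=\sum m_au_a$, and let $\xi=\sum_a(u_a/u)\,\partial/\partial u_a$. This
field satisfies $\xi(u)=1$ and $\xi(\arg t)=0$. As $u_a|x_a|$ is bounded, it
also satisfies
\begin{equation}\label{slow}
 \xi(h)=O(1/u),\qquad \xi(\log x)=u^{-1}\log|x|+O(1/u)
\end{equation}
for every local smooth function $h$ on $\W$ and every local equation $x$ of a
component of $D$. These conditions do not refer to the chart, and they are
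preserved by a partition of unity. So they hold for a global field $\xi$.

By \eqref{slow}, the Lie derivatives of $dx_a/x_a$, of $dz_j$ and of the
coefficients of $g$ are $O(1/u)$. Thus $L_\xi g=O(1/u)$. The flow of $\xi$
therefore identifies $W_t$ with a fibre over a fixed circle by a map which is
$u^{C}$-bi-Lipschitz for some $C$. Over that circle $\lambda$ has a positive
lower bound by compactness.
\end{proof}

We next need a quantitative form of the Kodaira--Spencer theorem. Call a
Hermitian metric on an $n$-fold \emph{uniform} if every point is the centre of
a holomorphic chart onto the unit ball in which the coefficients of the metric
are within $1/(2n)$ of $\delta_{ij}$ in $C^{n+10}$. For uniform metrics on
compact manifolds, the constants in the Sobolev inequalities and elliptic
estimates used below depend only on $n$.

\begin{lemma}\label{ks}
There is $c_n>0$ with the following property. Let $\Omega$ be a closed real
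$2$-form on a compact complex $n$-fold $M$ whose $(1,1)$-part $\omega$ is a
uniform metric. Put $\beta=\Omega^{0,2}$ and $\lambda=\min(1,\lambda(M,\omega))$.
If $\|\beta\|_{H^{n+2}}\le c_n\lambda$, then $M$ is K\"ahler.
\end{lemma}
\begin{proof}
All constants depend only on $n$. Put $\eta=\|\beta\|_{H^{n+2}}$. Since
$d\omega=-d(\beta+\bar\beta)$, the torsion operator
$\tau=[\Lambda,\partial\omega]$ has norm at most $C\eta$. The Hermitian
commutation relations \cite[VI.6.8 and VII.1]{Dem} give
$$
 \Delta_{\db}=\Delta_\partial+[\partial,\tau^*]-[\db,\bar\tau^*],\qquad
 \Delta_d=\Delta_\partial+\Delta_{\db}-[\partial,\bar\tau^*]-[\db,\tau^*].
$$
Let $Q_d,Q_\partial,Q_{\db}$ be the associated quadratic forms. Each
commutator contributes at most
$C\eta\,(Q_\partial(v)+Q_{\db}(v)+\|v\|^2)$. So if $c_n$ is small, then
\begin{equation}\label{forms}
 Q_d(v)\le3Q_{\db}(v)+C\eta\|v\|^2,\qquad
 Q_{\db}(v)\le2Q_\partial(v)+C\eta\|v\|^2 .
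\end{equation}
By the first inequality and the min-max principle, $\Delta_{\db}$ has at most
$b_2(M)$ eigenvalues below $\lambda/4$ on $2$-forms. By Fr\"olicher's
inequality, its kernel has dimension at least $b_2(M)$. Hence its positive
eigenvalues on $2$-forms are at least $\lambda/4$, and
$\sum_{p+q=2}h^{p,q}=b_2$. The latter equality implies that holomorphic
$2$-forms are closed.

Let $H$ and $G$ be the harmonic projection and the Green operator of
$\Delta_{\db}$. If $v$ is a $\Delta_{\db}$-harmonic $2$-form, then
$Q_\partial(\bar v)=0$. By \eqref{forms} and the spectral gap,
$\|H\bar v\|\ge\|v\|/2$. Applying this in bidegrees $(2,0)$ and $(0,2)$, we see
that $v\mapsto H\bar v$ is a bijection between the two harmonic spaces. So there
is a holomorphic $2$-form $\sigma$ with $H\bar\sigma=H\beta$ and
$\|\sigma\|\le2\eta$. Cauchy's estimates give $\|\sigma\|_{H^{n+2}}\le C\eta$.

Both $\beta$ and $\bar\sigma$ are $\db$-closed. Therefore
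$$
 \beta-\bar\sigma=\db a,\qquad a=\db^*G(\beta-\bar\sigma),\qquad
 \|a\|_{H^{n+3}}\le C\eta/\lambda .
$$
The form
$\Omega-\sigma-\bar\sigma-d(a+\bar a)=\omega-\partial a-\db\bar a$
is closed, real and of type $(1,1)$. Pointwise it differs from $\omega$ by at
most $Cc_n$, so it is positive if $c_n$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
In (1) the family is prepared after shrinking, and we write it as $\W$. We
apply Lemma~\ref{ks} to $|t|^{-8\varepsilon}\Omega_\varepsilon$ on $W_t$.

Near each point of $W_t$, the functions $\log x_a$ and $z_j$, with one
$\log x_a$ omitted, give a chart of fixed radius. In it the coefficients of
$\omega$ have bounded derivatives, and the eigenvalues of $\omega$ are at
least a constant times $|t|^{2\varepsilon}$. Substitute linear coordinates in
which $\omega'=|t|^{-8\varepsilon}\omega$ is Euclidean at the centre. The
matrix of this substitution has norm at most a constant times
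$|t|^{3\varepsilon}$. On the new unit ball, the $j$-th derivatives of the
coefficients of $\omega'$ are thus bounded by multiples of
$|t|^{-2\varepsilon+3j\varepsilon}$ for $j\ge1$. So $\omega'$ is uniform for
small $t$.

In the same charts, $\beta=|t|^{-8\varepsilon}\Omega_\varepsilon^{0,2}$ and its
derivatives are bounded by multiples of $|t|^{\kappa-2\varepsilon}$. The volume
of $(W_t,\omega')$ is at most a constant times $|t|^{-8n\varepsilon}u^n$.
Together with Lemma~\ref{gap}, this gives
$$
 \|\beta\|_{H^{n+2}}\le|t|^{\kappa-N\varepsilon},\qquad
 \lambda(W_t,\omega')\ge|t|^{N\varepsilon}
$$
for small $t$, where $N$ depends only on $n$. Fix $\varepsilon$ with
$2N\varepsilon<\kappa$. Then Lemma~\ref{ks} applies for all small $t\ne0$.

For (2), only finitely many irreducible components of $\X$ meet $X_0$. After
shrinking, each component either lies in $X_0$ or has a prepared resolution.
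By (1), every component of $X_t$, $t\ne0$, is the image of a compact K\"ahler
manifold.
\end{proof}

The form $\Omega$ also lets us specialize curves.

\begin{lemma}\label{curves}
Let $L$ be a $\Q$-line bundle on $\W$ with nonnegative degree on all curves in
$W_0$. After shrinking $\Delta$, it has nonnegative degree on all curves in
$W_t$ for $t$ outside a countable set.
\end{lemma}
\begin{proof}
By Lemma~\ref{form}, an effective $1$-cycle $C$ in $W_t$, $t\ne0$, has
$g_0$-area at most $c^{-1}\int_C\Omega$. The integral is constant on each
irreducible component of the relative Barlet space. By Bishop's theorem, as in
\cite{Fujiki}, every component not lying over $0$ is proper over $\Delta$. Its
image is a point or all of $\Delta$, and there are countably many components.
So for $t$ outside a countable set, each curve in $W_t$ deforms to an effective
cycle in $W_0$.
\end{proof}

\section{The MMP along a reducible fibre}\label{mmp}
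Classes on normal compact spaces are taken in real Bott--Chern cohomology,
and nefness is meant in the analytic sense. We use the following two results.

\begin{theorem}[{Hacon--Xie \cite[Theorem~1.4]{HX}}]\label{bpf}
Let $(S,B+\boldsymbol\beta)$ be a compact K\"ahler generalized klt pair such
that $B+\boldsymbol\beta_S$ is modified big and
$\alpha=K_S+B+\boldsymbol\beta_S$ is nef. Then $\alpha=h^*\gamma$ for a
contraction $h\colon S\to Z$ and a K\"ahler class $\gamma$ on $Z$.
\end{theorem}

\begin{theorem}[{Hu--Liu \cite[Theorem~1.3]{HLb}, using \cite{OAI}; special
case}]\label{scaling}
Let $W$ be a compact K\"ahler manifold, $B$ an snc boundary, and $\theta$ a
K\"ahler class with $K_W+B+\theta$ nef. Then a $(K_W+B)$-MMP with scaling of
$\theta$ exists and terminates. It ends with a good minimal model if $K_W+B$
is pseudoeffective, and with a Mori fibre space otherwise.
\end{theorem}

Write $N(\alpha)$ for the divisorial negative part of a pseudoeffective class
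on a manifold. For a class on a normal compact space $S$ and a prime divisor
$P$ over $S$, let $\nu_P(\alpha)$ be the coefficient of $P$ in $N(f^*\alpha)$,
where $f$ is a resolution on which $P$ appears. If $E\ge0$ is $f$-exceptional,
then by \cite[Lemma~2.4]{HLb}
\begin{equation}\label{negative}
 N(f^*\alpha+E)=N(f^*\alpha)+E .
\end{equation}

\begin{lemma}\label{stratum}
Let $(S,B)$ be a compact dlt pair with rational boundary, and let $\theta$ be
a K\"ahler class on $S$.
\begin{enumerate}
\item If $K_S+B+\theta$ is nef, then it is the pullback of a K\"ahler class by
a projective contraction $h$, and $-(K_S+B)$ is $h$-ample.
\item Suppose that $K_S+B+s\theta$ is pseudoeffective for $s$ in a bounded
open interval $I\subset\R_{>0}$. Then there is a finite subset of $I$ outside
which all the functions $s\mapsto\nu_P(K_S+B+s\theta)$ are locally affine.
\end{enumerate}
\end{lemma}
\begin{proof}
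Take a log resolution $f\colon W\to S$ whose exceptional divisors have positive
log discrepancy, with an effective exceptional divisor $C$ such that $-C$ is
$f$-ample. For small $\delta>0$ the class $\theta_W=f^*\theta-\delta C$ is
K\"ahler.

For (1), write $f^*(K_S+B)=K_W+B'$ and let $R$ be the strict transform of
$\lfloor B\rfloor$. For $0<\eta\ll\delta\ll1$, the divisor $B'+\delta C-\eta R$
has coefficients less than one and $\theta_W+\eta R$ is K\"ahler. These data
define a generalized klt pair with adjoint class $K_S+B+\theta$, so
Theorem~\ref{bpf} applies. The class of $-(K_S+B)$ is $\theta-h^*\gamma$, hence
this $\Q$-line bundle is $h$-ample.

For (2) we use a device from the proof of \cite[Lemma~5.1]{HLa}. Put
$B_W=f^{-1}_*B+\Exc f$. Then $K_W+B_W=f^*(K_S+B)+F$, where $F$ is exceptional
and positive along every exceptional divisor. For small $\delta$ we have
$$
 K_W+B_W+s\theta_W=f^*(K_S+B+s\theta)+(F-s\delta C),\qquad
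 F-s\delta C\ge0\quad(s\in I).
$$
Apply Theorem~\ref{scaling} with a large multiple of $\theta_W$. Its finitely
many scaling intervals cover $I$. On each of them, the pullback of the left
side to a common resolution is the sum of a nef class from the current model
and an effective divisor, exceptional over that model and affine in $s$. Now
use \eqref{negative} over that model and over $S$.
\end{proof}

By a \emph{model} we mean a proper flat $\V\to\Delta$ with connected fibres
and reduced central fibre $V$, such that $\V$ is normal, $K=K_\V$ is
$\Q$-Cartier and $(\V,V)$ is dlt. Its \emph{strata} are the lc centres of
$(\V,V)$. Each stratum $S$ is normal, and $K|_S=K_S+B_S$ for a dlt pair
$(S,B_S)$ with coefficients in $\{1-1/k:k\ge1\}\cup\{1\}$. The divisor
$\partial S=\lfloor B_S\rfloor$ is the union of the strata properly contained
in $S$. An intersection of strata is a union of strata, and every union of
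strata is seminormal. For these standard facts see \cite[Chapters~4 and~7]{Kol13},
and \cite{FujMMP,FujQL} for the analytic setting.

A \emph{scaling} on $\V$ is a collection $\omega=(\omega_S)$ of classes on
the strata, compatible with restriction, such that for some $s>0$ the class
$K+s\omega$ is K\"ahler on every stratum. Its \emph{threshold} $\lambda\ge0$ is
the infimum of such $s$. We do not ask that $\omega$ come from $\V$. If
$\lambda=0$, then $K$ is nef on every component of $V$.

\begin{lemma}\label{contraction}
Suppose $\lambda>0$ and put $\alpha=K+\lambda\omega$. There is a projective
contraction $h\colon\V\to\Z$ over $\Delta$, with $\Z$ normal and $-K$
$h$-ample, which contracts a curve in $V$ exactly when $\alpha$ has degree zero
on it. There is at least one such curve.
\end{lemma}
\begin{proof}
Take $s>\lambda$ with $K+s\omega$ K\"ahler. The class
$\alpha=(1-\lambda/s)K+(\lambda/s)(K+s\omega)$ is nef on each stratum $S$. So
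Lemma~\ref{stratum}(1) gives $h_S\colon S\to Z_S$ and a K\"ahler class
$\gamma_S$ with $\alpha|_S=h_S^*\gamma_S$. By the choice of $\lambda$, some
$h_S$ is not an isomorphism. The ideal $\I_S\subset\cO_S$ of $\partial S$ is the
multiplier ideal of $(S,B_S)$. Relative Nadel vanishing gives
\begin{equation}\label{nadel}
 R^ih_{S*}\I_S=0\qquad(i>0).
\end{equation}

We claim that every union $T$ of strata has a proper map $h_T\colon T\to Z_T$
with projective fibres and $h_{T*}\cO_T=\cO_{Z_T}$ that contracts exactly the
$\alpha$-trivial curves. Such a map is unique. Suppose first that it exists.
Its restriction to a smaller union $T'$ has Stein factorization $h_{T'}$.
By seminormality, the ideal of $T'$ in $T$ has a filtration whose quotients
are the $\I_S$ for the strata $S\subset T$ not contained in $T'$. By
\eqref{nadel}, this ideal has no higher direct images. Hence $Z_{T'}\to Z_T$ is
a closed embedding, and the case $T'=\varnothing$ gives $R^1h_{T*}\cO_T=0$.

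We construct $h_T$ by induction on the number of strata in $T$. Let $S$ be a
maximal one and $T'$ the union of the others. By seminormality, $T$ is the
pushout of $S$ and $T'$ along $\partial S$. We have just seen that
$Z_{\partial S}$ is a closed subspace of both $Z_S$ and $Z_{T'}$. Let $Z_T$ be
their pushout. Then $h_S$ and $h_{T'}$ glue, and
$$
 h_{T*}\cO_T=\cO_{Z_S}\times_{\cO_{Z_{\partial S}}}\cO_{Z_{T'}}=\cO_{Z_T}.
$$
The fibres are projective because $-K$ is ample on their components. This
proves the claim.

Since $h_{V*}\cO_V=\cO_{Z_V}$ and $R^1h_{V*}\cO_V=0$, the map $h_V$ extends over
a smaller disc \cite[Proposition~11.4]{KM92}. Let $h$ be the Stein
factorization of the extension. Then $-K$ is ample on the fibres of $h$ in
$V$, hence $h$-ample after shrinking.
\end{proof}

\begin{proposition}\label{minimal}
Let $\X\to\Delta$ be prepared, with connected fibres and reduced central
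fibre. Suppose that some component of $X_0$ has nonnegative Kodaira dimension.
Then there is a $K$-nonpositive bimeromorphic contraction
$\X\dashrightarrow\Y$ to a model such that $K_\Y$ is nef on every component of
the central fibre $Y$. Every contracted component of $X_0$ has Kodaira
dimension $-\infty$. The spaces $\X$ and $\Y$ have a common resolution that
is projective over both.
\end{proposition}
\begin{proof}
The K\"ahler class of $X_0$ defines a scaling on $\X$. We first describe one
step, starting from a model $\V$ with threshold $\lambda>0$. Let $h$ be as in
Lemma~\ref{contraction}. If $h$ lowers the dimension of a component $S$ of
$V$, then $S$ has Kodaira dimension $-\infty$, because $-(K_S+B_S)$ is
$h_S$-ample. So $h$ does not lower the dimension of the given component, and
$h$ is bimeromorphic. Let $\Sigma\subset\Z$ be the locus over which $h$ is not
an isomorphism. It has codimension at least two and meets the central fibre.

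Let $h^+\colon\V^+\to\Z$ be the relative canonical model of $\V$
\cite[Theorem~1.8]{FujMMP}. It extracts no divisor, and $K^+=K_{\V^+}$ is
$\Q$-Cartier and $h^+$-ample. Resolving the main component of
$\V\times_\Z\V^+$, we get projective maps $a,b$ to $\V,\V^+$ with
$$
 a^*K=b^*K^++E,\qquad E\ge0 .
$$
The divisor $-E$ is nef over $\Z$, and it is positive on some curve in each
fibre over $\Sigma$. By the negativity lemma \cite[Lemma~3.39]{KM98},
\begin{equation}\label{support}
 \Supp E\ \text{ is the full inverse image of }\Sigma .
\end{equation}
Thus log discrepancies increase strictly over $\Sigma$ and do not change
elsewhere. It follows that $\V^+$ is a model. Its strata $S^+$ are the
transforms of the strata $S$ with $h(S)\not\subset\Sigma$.

Each $S^+$ is projective over $Z_S$. Define $\omega^+$ by requiring that
$K^++\lambda\omega^+$ be the pullback of $\gamma_S$ on $S^+$. These classes are
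compatible with restriction, as one checks on common resolutions. Since $K^+$
is ample over $Z_S$, the class $K^++s\omega^+$ is K\"ahler for $s$ slightly less
than $\lambda$. So $\omega^+$ is a scaling with smaller threshold. By
adjunction, $E$ induces an effective divisor $E_S$ on a common resolution of
$S$ and $S^+$, which measures the increase of log discrepancies from
$(S,B_S)$ to $(S^+,B_{S^+})$. Omitting pullbacks, we have
\begin{equation}\label{step}
 (K+s\omega)|_S=(K^++s\omega^+)|_{S^+}+(1-s/\lambda)E_S .
\end{equation}

It remains to show that the threshold reaches zero after finitely many steps.
We follow Shokurov's special termination argument \cite{FujST}. Suppose that
there is an infinite sequence of steps $\V_i\dashrightarrow\V_{i+1}$, with
thresholds $\lambda_0>\lambda_1>\cdots$ and loci $\Sigma_i$. After dropping
finitely many steps, no stratum is lost. We show by induction on $\dim S$ that
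the image of the transform $S_i$ of a stratum $S$ avoids $\Sigma_i$ for
$i\gg0$. Applied to the components, this is a contradiction.

The assertion is clear for points. In general we may assume by induction that
the image of $\partial S_i$ always avoids $\Sigma_i$. Then
$S_i\dashrightarrow S_{i+1}$ is an isomorphism near the boundaries. Write $A_i$
for log discrepancy with respect to $(S_i,B_{S_i})$. If a prime divisor
$P\subset S_{i+1}$ lies over $\Sigma_i$, then by \eqref{support}
$$
 A_0(P)\le A_i(P)<A_{i+1}(P)\in\{1/k:k\ge1\}.
$$
The centre of $P$ on $S_0$ is not contained in $\partial S_0$, and only finitely
many such divisors over $S_0$ have $A_0(P)<1$. Each of them occurs for only
finitely many $i$, since $\{1/k\}$ contains no infinite increasing sequence.
So we may assume that no divisor of $S_{i+1}$ lies over $\Sigma_i$. Then the
divisor $E_{S,j}$ of the $j$-th step is exceptional over $S_i$ for all $i>j$.

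Replacing $\omega$ by a suitable $K+s\omega$ only reparametrizes the sequence,
so we may also assume that $\omega$ is K\"ahler on $S_0$. For
$\lambda_i\le s\le\lambda_{i-1}$, the transform of $K+s\omega$ is nef on $S_i$.
By \eqref{negative} and \eqref{step},
$$
 \nu_P\bigl((K+s\omega)|_{S_0}\bigr)
 =\sum_j\max(0,1-s/\lambda_j)\operatorname{ord}_PE_{S,j}
 \qquad(s>\inf_j\lambda_j).
$$
Whenever $E_{S,j}\ne0$, one of these functions has a corner at $\lambda_j$. By
Lemma~\ref{stratum}(2), $E_{S,j}=0$ for $j\gg0$. By \eqref{support}, the image
of $S_j$ then avoids $\Sigma_j$. This completes the induction.
\end{proof}

\section{Lifting pluricanonical forms}\label{extension}
Let $\Y$ be as in Proposition~\ref{minimal}. The next statement is the point at
which Theorem~\ref{stability} enters.

\begin{proposition}\label{klt}
For every $m\ge1$ there is, near $Y$, an effective $\Q$-divisor
$B\sim_\Q(m-1)K_\Y$ such that $(\Y,B)$ is klt.
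\end{proposition}
\begin{proof}
Take a prepared resolution $\pi\colon\W\to\Y$ dominating $\X$. Put
$L=\pi^*K_\Y$, so that $K_\W=L+E$ with $E\ge0$ and $\pi$-exceptional.
Choose $t\ne0$ small and very general. By Theorem~\ref{stability}, $W_t$ is
K\"ahler. By Lemma~\ref{curves}, $L$ has nonnegative degree on its curves. By
generic base change, every pluricanonical form on $W_t$ extends to $\W$.

We first show that $L|_{W_t}$ is semiample. If $K_{W_t}$ were not
pseudoeffective, then $W_t$ would be uniruled \cite{Ou}. A free rational curve
$C\not\subset\Supp E$ would satisfy $L\cdot C\le K_{W_t}\cdot C<0$, which is
impossible. So by Theorem~\ref{scaling}, $W_t$ has a good minimal model $M$.
On a common resolution $\mu\colon W'\to W_t$, $\nu\colon W'\to M$ with $\nu$
projective, we have $\mu^*K_{W_t}=\nu^*K_M+N$, where $N\ge0$ is
$\nu$-exceptional. For divisible $k$, the fixed part of $|k\mu^*K_{W_t}|$ is
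$kN$, and all sections of $kK_\W$ vanish along $kE$. Hence
$$
 \mu^*L=\nu^*K_M+N',\qquad 0\le N'\le N .
$$
The divisor $N'$ is $\nu$-exceptional and $\nu$-nef, so it is zero by the
negativity lemma.

It follows that some multiple $qL$ is generated along $W_t$ by sections on
$\W$. Its base locus has discrete image in $\Delta$, so after shrinking it lies
in $W_0$. Blow up the base ideal and take the Stein factorization of the
resulting map to $\mathbf P^k\times\Delta$. Then flatten \cite{Hir}, resolve the
base and normalize. We obtain a normal projective modification $\W'\to\W$ and
an equidimensional map $f\colon\W'\to\mathcal T$ with connected fibres, where
$\mathcal T$ is smooth and projective over $\Delta$, such that
$$
 qL\sim f^*A+F\qquad\text{on }\W'.
$$
Here $F\ge0$ is supported on the central fibre, and $A$ is the pullback of a
relatively ample divisor by a modification.

We claim that $F$ is a pullback. The argument goes back to \cite{Kaw}, and we
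use it in the form of \cite[Lemma~2.2]{HLb}. For each component $Q$ of $T_0$,
take the least $d_Q\ge0$ such that $d_Qf^*Q\ge F$ over the general point of $Q$.
By equidimensionality, $G=f^*(\sum d_QQ)-F$ is effective, and it omits a
component of each $f^{-1}(Q)$. If $G\ne0$, then by connectedness the fibre over
a general point of some $Q$ has a component $U$ that meets $\Supp G$ without
being contained in it. The space $U$ is K\"ahler, $G|_U$ is effective and
nonzero, and $-G|_U\sim_\Q qL|_U$ is nef. This is a contradiction.

Thus $qL\sim_\Q f^*D$ with $D=A+\sum d_QQ$. The divisor $D$ is nef on $T_0$,
since its pullback is nef on each component of the K\"ahler space $W'_0$. Write
$D\sim_\Q H+R$ with $H$ relatively ample and $R\ge0$. For rational
$0<\delta<1$,
$$
 D\sim_\Q\bigl((1-\delta)D+\delta H\bigr)+\delta R ,
$$
and the first summand is relatively ample near $T_0$. Take $\delta$ small and
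represent that summand by a general member of a large multiple, divided by the
multiple. Pull back by $f$, multiply by $(m-1)/q$ and push forward to $\Y$.
Since $\Y$ is klt, Bertini's theorem shows that the resulting $B$ is as
required.
\end{proof}

The following form of Koll\'ar's torsion freeness is essentially in
\cite{Nak87}. We recall the proof, since the total space is not K\"ahler.

\begin{lemma}\label{torsion}
Let $p\colon\W\to\Delta$ be prepared. Let $M$ be a line bundle with
$M\sim_\Q K_\W+\Theta$, where $\Theta$ has snc support and coefficients in
$[0,1)$. Then the sheaves $R^ip_*M$ are torsion free at $0$.
\end{lemma}
\begin{proof}
Take the cyclic cover defined by $M-K_\W\sim_\Q\Theta$, and apply semistable
reduction \cite{KKMS} to it. We get a generically finite projective map
$\rho\colon\W''\to\W$ from a disjoint union of semistable families over finite
covers of $\Delta$. By the trace map and Grauert--Riemenschneider vanishing, $M$
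is a direct summand of $R\rho_*\cO(K_{\W''})=\rho_*\cO(K_{\W''})$. So we may
assume that $M=K_\W$ and that $W_0$ is reduced.

As $W_0$ is snc with K\"ahler components, the maps
$H^j(W_0,\C)\to H^j(W_0,\cO)$ are surjective. They factor through
$H^j(\cO_\W/t^k)$ for every $k$. Hence the numbers $h^j(W_t,\cO)$ are constant
near $0$ \cite{DJ}. By Serre duality so are the $h^i(W_t,K_\W|_{W_t})$, and
Grauert's theorem shows that the $R^ip_*\cO(K_\W)$ are locally free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We apply semistable reduction. The fibres over $t\ne0$ change only
bimeromorphically. Each $\Gamma_i$ is the generically finite image of a
component of the new central fibre, whose plurigenera are at least as large.
So we may assume that $\X$ is prepared and $X_0$ is reduced. By upper
semicontinuity, it suffices to prove
\begin{equation}\label{rank}
 \sum_iP_m(\Gamma_i)\le\operatorname{rank}p_*\cO_\X(mK_\X).
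\end{equation}
This may be checked on a disc depending on $m$. We may assume that the left
side is positive, and we take $\Y$ from Proposition~\ref{minimal}. Put
$\F=\cO_\Y(mK_\Y)$, and write $p$ for all maps to $\Delta$. Since
$\X\dashrightarrow\Y$ is a $K$-nonpositive contraction,
$p_*\F=p_*\cO_\X(mK_\X)$.

Let $B$ be as in Proposition~\ref{klt}, and let $\pi\colon\W\to\Y$ be a prepared
log resolution of $(\Y,Y+B)$. Write $K_\W=\pi^*K_\Y+E$ and set
$$
 G=(m-1)E+\pi^*B,\qquad
 M=mK_\W-\lfloor G\rfloor\sim_\Q K_\W+\{G\}.
$$
A local section of $\F$ pulls back to a section of $mK_\W$ whose divisor is
integral and at least $mE$. The coefficients of $G-mE=\pi^*B-E$ are less than
one, so this divisor is at least $\lfloor G\rfloor$. Hence $\pi_*M=\F$. By
relative Kawamata--Viehweg vanishing, $R^i\pi_*M=0$ for $i>0$. So $R^1p_*\F$ is
torsion free at $0$ by Lemma~\ref{torsion}, and therefore
$$
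 \operatorname{rank}p_*\F=h^0(Y,\F/t\F).
$$

Since $\Y$ is klt, $\F$ is Cohen--Macaulay \cite[Corollary~5.25]{KM98}, and so
is $\F/t\F$. Its sections thus extend across subsets of codimension two in $Y$.
Outside such a subset, $\Y$ is smooth and $Y$ is snc with at most two branches.
Indeed, a subvariety of codimension one in $Y$ is either a stratum or meets
the smooth locus of the Cartier divisor $Y$.

If $P_m(\Gamma_i)>0$, then $\Gamma_i$ is bimeromorphic to a component $S$ of $Y$.
An $m$-canonical form on $\Gamma_i$ gives one on the smooth locus of $S$. Viewed
as a section of $m(K_S+\partial S)$ on the snc locus, it vanishes along
$\partial S$, so it extends by zero to the other components. We obtain an
injection
$$
 \bigoplus_iH^0(\Gamma_i,mK_{\Gamma_i})\hookrightarrow H^0(Y,\F/t\F),
$$
which proves \eqref{rank}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{canonical}]
Near $X_0$ the space $\X$ is normal and the fibres are connected. By
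Theorem~\ref{main}, $P_m(X_0)\le P_m(X_t)$. For the converse, let
$\mathcal G=p_*\cO_\X(mK_\X)$, where $\cO_\X(mK_\X)$ is reflexive. Restriction
embeds $\mathcal G_0/t\mathcal G_0$ into the space of $m$-canonical forms on
the smooth locus of $X_0$. This space has dimension $P_m(X_0)$, because $X_0$
is canonical. So $P_m(X_t)\le\operatorname{rank}\mathcal G\le P_m(X_0)$ for
general $t$. By Theorem~\ref{stability}, a prepared resolution of $\X$ has
K\"ahler fibres over a punctured disc. By \cite[Corollary~1.2]{HLa}, all
plurigenera are constant there.
\end{proof}

\end{document}
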